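\documentclass{elsart}
\usepackage{amsmath,amssymb}
\begin{document}
\begin{frontmatter}
\title{The excess number of percolation clusters on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mean number of clusters in critical site percolation is studied, through the constant term, on triangular-lattice discretizations of closed polyhedral surfaces of any genus. We prove that the excess converges once the bulk term and a local term for each conical point are removed. The limit is $-(5\sqrt3/8\pi)\ln(\det'\Delta/A)$ plus a function of the conformal class, where $\Delta$ is the Laplacian and $A$ is the area. In genus zero this determines the shape dependence completely. For tetrahedra it is given by the Dedekind eta function.
\end{abstract}
\end{frontmatter}

\section{Introduction}

At the percolation threshold, the number of clusters in a large system is proportional to its area, with a coefficient that changes from lattice to lattice. What remains when this bulk term is removed comes from the largest clusters. It is therefore expected to be insensitive to the lattice, but to depend on the shape of the system. Closed surfaces are the natural setting for this excess number $b$, since they have no edge term to mask it.

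On the flat torus, $b$ was measured by Ziff, Finch and Adamchik \cite{ZFA} and calculated with the Coulomb gas by Kleban and Ziff \cite{KZ}. Ziff, Lorenz and Kleban \cite{ZLK} added the dependence on the twist, and proposed that other closed surfaces have their own values of $b$. The sphere was later simulated by Lorenz and Ziff \cite{LZ}. Conformal field theory suggests what to expect. Cluster numbers are $Q$-derivatives of the Potts free energy at $Q=1$, where the central charge has slope $5\sqrt3/4\pi$. Polyakov's anomaly \cite{Polyakov} and the logarithms of Cardy and Peschel \cite{CP} should then appear with this coefficient. Kov\'acs, Igl\'oi and Cardy \cite{KIC} applied this non-rigorous reasoning to corners.

On the rigorous side, Smirnov \cite{Smirnov} and Camia and Newman \cite{CN,CN2} established the planar scaling limit, and Hongler and Smirnov \cite{HS} counted the clusters crossing a rectangle. Werner \cite{Werner} related the outer boundaries of clusters to Brownian loops. These loops are connected to determinants by work of Dub\'edat \cite{Dubedat} and Ang et al.\ \cite{APPS}, extended to other continuum loop measures by Park, Pfeffer and Sheffield \cite{PPS}. The closest lattice result known to us, by Izyurov and Khristoforov \cite{IK}, concerns the determinant of the discrete Laplacian on subdivided surfaces.

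Here we prove that $b$ exists on every closed surface built from equilateral triangles, and we find its exact variation within each conformal class. For surfaces with the topology of a sphere this gives $b$ in closed form.

\section{The excess number on a closed surface}

Let $S$ be a closed, connected, oriented surface of area $A$, triangulated as a simplicial complex by equilateral triangles of side 1. A vertex $v$ of degree $d_v\ge3$ is the tip of a cone of angle $\pi d_v/3$. Elsewhere the metric is flat, and it makes $S$ a Riemann surface. Let $\det'\Delta$ be the zeta-regularized product of the nonzero eigenvalues of its Friedrichs Laplacian $\Delta\ge0$.

Divide each triangle into $L^2$ equal triangles, and occupy the sites of the resulting lattice independently with probability $1/2$. Let $N(S,L)$ be the mean number of occupied clusters. Let $n_c$ be the number of clusters per unit area on the planar triangular lattice with unit bond length. Our main result is the following.

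{\it There are functions $F_d(L)$, the same for all surfaces, such that as $L\to\infty$
\begin{equation}
N(S,L)=n_cAL^2+\sum_vF_{d_v}(L)+b(S)+o(1),
\label{eq:main}
\end{equation}
with
\begin{equation}
b(S)=-\frac{5\sqrt3}{8\pi}\ln\frac{\det'\Delta}{A}+B(S).
\label{eq:b}
\end{equation}
Here $B(S)$ depends only on the conformal class of $S$, and $B=0$ in genus zero. Moreover $F_6=0$, and}
\begin{equation}
F_d(L)=\frac{5\sqrt3}{4\pi}\,\beta_d\ln L+o(\ln L),\qquad
\beta_d=\frac1{12}\Big(\frac6d-\frac d6\Big).
\label{eq:F}
\end{equation}

Eq.~(\ref{eq:F}) is the term anticipated by \cite{CP}. The shape enters only through (\ref{eq:b}). In particular, if $S$ and $S'$ are conformally equivalent and have the same number of vertices of each degree, then
\begin{equation}
\lim_{L\to\infty}\,[N(S,L)-N(S',L)]=\frac{5\sqrt3}{8\pi}\ln\frac{\det'\Delta_{S'}}{\det'\Delta_S}.
\label{eq:diff}
\end{equation}
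In genus zero the conformal equivalence is automatic.

It is convenient to count interfaces instead of clusters. In each small triangle containing both occupied and vacant sites, join the midpoints of the two edges with unlike ends. These segments form $N_\Gamma$ disjoint loops. Let $\rho$ be the dimension of the subspace of $H_1(S;\mathbb Z_2)$ spanned by them. The exact homology sequence of $S$ relative to the loops shows that they cut $S$ into $1+N_\Gamma-\rho$ pieces. Each piece contains one cluster, occupied or vacant. By the symmetry between the two colors,
\begin{equation}
2N(S,L)=1+\langle N_\Gamma\rangle-\langle\rho\rangle .
\label{eq:euler}
\end{equation}

As in the interpretation of $b$ given in \cite{ZLK}, we separate the loops by size. Section 3 treats the large loops. Section 4 derives (\ref{eq:main})--(\ref{eq:F}) with a constant $\lambda$ in place of $5\sqrt3/4\pi$, and Section 5 evaluates $\lambda$.

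\section{Conformal invariance of the large loops}

Loops are compared in the uniform distance, up to reparametrization. The Russo--Seymour--Welsh (RSW) bounds hold on $S$, including in annuli around a vertex, since these are covered by a bounded number of flat rectangles. With the BK inequality they have three standard consequences. The number of interface arcs crossing a fixed annulus has an exponential tail, uniformly in $L$. The loop configurations have subsequential limits \cite{AB}. A given point almost surely lies on no limiting loop.

Points visited twice, by one limiting loop or by two, are four-arm points. They form a set of dimension at most $2-5/4<1$ \cite{SW}, so no arc is traced twice.

We use two further theorems about a planar Jordan domain $D$.
\begin{itemize}
\item[(a)] The loops $\Gamma_D$, taken with a boundary of one color, and the collection $\omega_D$ of crossed topological rectangles converge jointly to a conformally invariant limit \cite{CN}, \cite[\S2.3]{GPS}. In the limit, $\Gamma_D$ is a measurable function of $\omega_D$ \cite[Thm.~6.10]{HoldenSun}.
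\item[(b)] If $D$ is cut by finitely many curves of finite length with finitely many double points, then $\omega_D$ is a measurable function of its restrictions to the open pieces \cite[Thm.~1.19]{SS}.
\end{itemize}
Sun, Xu and Zhuang \cite{SXZ} used (b) to pass from discs to annuli. The same idea gives the following.

{\it The loops on $S$ converge in law. Let $f:U\to U'$ be a conformal bijection between open subsets of two such surfaces, either of which may be replaced by the plane. Then $f$ carries the law of the limiting loops contained in $U$ to that of the limiting loops contained in $U'$.}

The sets may contain vertices, and may be the whole surfaces. For the proof, remove from $U$ the vertices of the first surface and the preimages of those of the second. Give the remainder a locally finite smooth triangulation, so fine that the star $D$ of each of its vertices, and also $f(D)$, is isometric to a planar Jordan domain. On each surface, take any subsequential limit of the loops jointly with all the pairs $(\Gamma_D,\omega_D)$.

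The restrictions of $\omega$ to the open triangles are independent, and by (a) $f$ preserves their laws. We may thus couple the two limits so that these restrictions correspond under $f$. By (b) and (a) they determine each $\Gamma_D$, and by conformal invariance the rule is the same for $D$ and $f(D)$. On the lattice, the interface arcs in the interior of $D$ do not depend on the boundary condition. Hence the two limits have the same arcs inside every star.

A loop in $U$ avoids the removed points, so it is a finite cyclic chain of overlapping arcs, each inside a star. Since no arc is traced twice, each has a unique position in the second configuration, and overlapping arcs have overlapping positions. The image of the loop therefore runs around a single loop of the second configuration, and it does so only once. The argument is symmetric, which proves the invariance. Taking $f$ to be the identity shows that all subsequential limits agree.

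We write $\nu(h)=\langle\sum_\gamma h(\gamma)\rangle$ for the mean of a sum over limiting loops. By the exponential tails, this is the limit of the lattice means whenever $h$ is bounded, continuous, and zero on all sufficiently small loops. Homology classes are stable under uniform convergence, so $\langle\rho\rangle$ also converges to a conformal invariant.

We compare $\nu$ with the Brownian loop measure
\begin{equation}
\mu=\int_0^\infty\frac{ds}{s}\int_S dA(x)\,p_s(x,x)\,P_s^x .
\label{eq:mu}
\end{equation}
Here $p_s$ is the kernel of $e^{-s\Delta}$, and $P^x_s$ is the law of the Brownian bridge of duration $T=s$ from $x$ to itself. The restriction of $\mu$ to the loops in a subdomain depends only on that subdomain. Up to a change of time, $\mu$ is conformally invariant \cite{LW,APPS}. The vertices play no role in this, since Brownian motion does not hit them.

In the plane, define the hull of a loop by filling in the bounded components of its complement. Werner \cite{Werner} proved that the hulls under $\nu$ and under $\mu$ have proportional measures. Let $\lambda$ be the ratio of the first to the second.

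Now fix $\epsilon=1/10$. Every point of $S$ is within $1/\sqrt3$ of a vertex, so a loop of diameter at most $\epsilon$ lies in a ball of radius $0.7$ about some vertex. This ball is a disc inside the star of the vertex, and we form the hull there.

The hull has the same diameter as the loop. Indeed, on a cone of angle at least $\pi$, the distance from a fixed point has no local maximum. Its square is strictly convex along rays from the tip, and increases from the tip along the opposite ray. Thus the diameter of the hull is attained on its boundary. In particular, the hull does not depend on the choice of ball.

Classify the hulls by the first of these balls that contains them, and map that ball conformally into the plane. This gives
\begin{equation}
\nu(h)=\lambda\,\mu(h)
\label{eq:werner}
\end{equation}
for every bounded function $h$ of the hull that is supported on loops of diameter at most $\epsilon$ and vanishes on all sufficiently small loops. Both sides are finite.

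\section{The origin of the determinant}

Let $\psi(\gamma)$ equal 1 if the diameter of $\gamma$ is at most $\epsilon/2$, equal 0 if it is at least $\epsilon$, and be linear in the diameter in between. Let $w_v(\gamma)$ be the fraction of $\gamma$ lying in the Voronoi cell of the vertex $v$. This fraction is measured by length for lattice loops and by time for Brownian loops, so that $\sum_vw_v=1$.

A loop with $\psi w_v>0$ lies well inside the star of $v$, and that star is determined by $d_v$. The lattice mean of $\sum_\gamma\psi w_v$ is therefore {\it exactly} a function $u_{d_v}(L)$, the same on every surface. Eq.~(\ref{eq:euler}) becomes
\begin{equation}
2N(S,L)=1+\sum_vu_{d_v}(L)+\nu(1-\psi)-\langle\rho\rangle+o(1),
\label{eq:split}
\end{equation}
where $\langle\rho\rangle$ now denotes the limit. No rate of convergence is needed, because the small loops have not been approximated.

We next make the same separation for $\mu$. The heat trace on $S$ satisfies \cite{Kokotov}
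\begin{equation}
{\rm Tr}\,e^{-s\Delta}=\frac{A}{4\pi s}+\sum_v\beta_{d_v}+O(e^{-c/s}),\qquad s\to0 .
\label{eq:heat}
\end{equation}
By (\ref{eq:mu}), $\mu(T\in ds)={\rm Tr}\,e^{-s\Delta}\,ds/s$. As in \cite{APPS}, the Mellin transform defining $\det'\Delta$ then gives
\begin{equation}
\mu(\delta\le T\le At)=\ln t+\gamma_E-\ln\frac{\det'\Delta}{A}
+\frac{A}{4\pi\delta}-(\ln\delta+\gamma_E)\sum_v\beta_{d_v}+o(1)
\label{eq:mellin}
\end{equation}
as $t\to\infty$ and $\delta\to0$, where $\gamma_E$ is Euler's constant.

The mass $\mu(\psi w_v;\,T\ge\delta)$ is finite and depends only on $d_v$ and $\delta$. The area $A=\sum_v\sqrt3\,d_v/12$ is also a sum over vertices. Finally, $\mu(1-\psi;\,T\le t)$ is finite, by the Gaussian heat-kernel bounds on $S$, which is bi-Lipschitz to a smooth surface. Subtracting $\mu(\psi;\,\delta\le T\le At)$ from (\ref{eq:mellin}), we find that
\begin{equation}
H(S)\equiv\lim_{t\to\infty}[\mu(1-\psi;\,T\le At)-\ln t]
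=\gamma_E-\ln\frac{\det'\Delta}{A}+\lim_{\delta\to0}\sum_va_{d_v}(\delta),
\label{eq:H}
\end{equation}
with functions $a_d(\delta)$ that do not depend on $S$.

Each $a_d(\delta)$ has a limit $a_d$ separately. For $d=4$, take $S$ to be the octahedron. For other $d$, take the bipyramid with two vertices of degree $d$ and $d$ vertices of degree 4.

Now let $S'$ be conformally equivalent to $S$. Identify the two surfaces, and mark the quantities defined by the metric of $S'$ with primes. They share the measures $\nu$ and $\mu$. We claim that
\begin{equation}
\nu(\psi'-\psi)=\lambda\,\mu(\psi'-\psi)=\lambda\,[H(S)-H(S')].
\label{eq:compare}
\end{equation}

For the first equality, let $\psi_0$ be the indicator that the $S$-diameter is less than $\epsilon_0$. Choose $\epsilon_0$ so small that such loops have $\psi=\psi'=1$ and the same hull on both surfaces. Then $\psi-\psi_0$ is a function of the hull on $S$, and $\psi'-\psi_0$ is a function of the hull on $S'$. Apply (\ref{eq:werner}) to each and subtract.

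For the second equality we must exchange the cutoffs $T\le At$ and $T'\le A't$. The change of time gives
\begin{equation}
\frac{T'}{A'}-\frac TA=\int_0^Tg(\gamma(s))\,ds,\qquad
g=\frac1{A'}\frac{dA'}{dA}-\frac1A ,
\label{eq:time}
\end{equation}
and $g$ is integrable with mean zero. For $s\ge2$ the kernel $p_{s/2}$ is uniformly bounded. Under $\int dA(x)\,p_s(x,x)P_s^x$, each half of the loop therefore has a bounded density with respect to stationary Brownian motion. By the $L^1$ ergodic theorem, the integral of the absolute value of (\ref{eq:time}) under this measure is $o(s)$. For fixed $\alpha>0$, Markov's inequality gives
\begin{align*}
&\mu\big(1-\psi;\ T\le At,\ T'>(1+\alpha)A't\big)\\
&\qquad\le\mu(1-\psi;\ T\le2,\ T'>A't)+\frac1{\alpha t}\int_2^{At}o(s)\,\frac{ds}s ,
\end{align*}
and both terms tend to zero as $t\to\infty$. Writing $1-\psi=(1-\psi')+(\psi'-\psi)$, we obtain
\[
H(S)\le H(S')+\mu(\psi'-\psi)+\ln(1+\alpha).
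\]
Letting $\alpha\to0$, and then exchanging the two surfaces, proves (\ref{eq:compare}).

Eq.~(\ref{eq:compare}) says that $\nu(1-\psi)-\lambda H(S)$ is a conformal invariant. Combining this with (\ref{eq:split}) and (\ref{eq:H}) gives
\begin{equation}
N(S,L)=\sum_vG_{d_v}(L)-\frac\lambda2\ln\frac{\det'\Delta}{A}+B(S)+o(1),
\label{eq:G}
\end{equation}
where $G_d=(u_d+\lambda a_d)/2$ and $B$ depends only on the conformal class.

It remains to analyze $G_d$. Subdividing $S$ by an integer factor $k$, and enlarging the new triangles to unit size, gives a surface $kS$ with $N(kS,L)=N(S,kL)$. The conformal class is unchanged, and the new vertices have degree 6. By (\ref{eq:heat}), $\ln(\det'\Delta/A)$ decreases by $2\ln k\sum_v\beta_{d_v}$.

For a flat torus and $k=2$, (\ref{eq:G}) thus gives $G_6(2L)=4G_6(L)+o(1)$. Summing the errors as a geometric series,
\[
G_6(L)=\lim_{j\to\infty}4^{-j}G_6(2^jL)+o(1)=\frac{\sqrt3}{2}\,n_cL^2+o(1),
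\]
where the limit is identified by the definition of the bulk density. Setting $F_d=G_d-(d/6)G_6$ now turns (\ref{eq:G}) into (\ref{eq:main}).

We are free to add a multiple of $6-d$ to $F_d$, since $\sum_v(6-d_v)$ is six times the Euler characteristic. There is only one conformal class in genus zero, and we use this freedom to make $B$ vanish on it.

Comparing $S$ with $2S$, for the octahedron and the bipyramids, gives
\begin{equation}
F_d(2L)-F_d(L)\to\lambda\beta_d\ln2 .
\label{eq:double}
\end{equation}
We also have $F_d(L')-F_d(L)=O(1)$ for $L\le L'\le2L$. To see this, work in lattice units. Then $u_d(L)-(d/6)u_6(L)$ is the integral of the difference between the $\psi$-weighted loop densities on the cone and on the plane. This difference vanishes beyond distance $3\epsilon L$ from the tip. Changing $L$ to $L'$ thus affects only loops of diameter comparable to $L$ within distance $O(L)$ of the tip, and their mean number is bounded by RSW. With (\ref{eq:double}), this yields $F_d(L)=\lambda\beta_d\ln L+o(\ln L)$.

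\section{The value of $\lambda$}

We find $\lambda$ from an exact identity in a planar domain. Represent the sites by hexagons, and let $\Omega$ be a simply connected union of them. Split its boundary into arcs $I$ and $J$ at two corners, each belonging to a single hexagon of $\Omega$. The interfaces inside $\Omega$ consist of $\ell$ loops, together with chords that end on the boundary. Let $c_{II}$, $c_{IJ}$ and $c_{JJ}$ count the chords according to their ends, and let $e_I$ and $e_J$ count the ends on each arc.

Let $Y(\Omega)$ be the number of occupied clusters that avoid $I$, plus the number of vacant clusters that avoid $J$. Counting both colors, $1+c_{II}+c_{IJ}+c_{JJ}$ clusters touch the boundary, $1+c_{IJ}$ of these touch both arcs, and $\ell$ further clusters touch neither. Color symmetry and the relation $e_I-e_J=2(c_{II}-c_{JJ})$ give
\begin{equation}
\langle Y\rangle=\big\langle\ell+\tfrac12(c_{II}+c_{JJ})\big\rangle
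=\langle\ell+c_{JJ}\rangle+\tfrac14\langle e_I-e_J\rangle .
\label{eq:Y}
\end{equation}

Now remove a set $K$ attached to the middle of $I$, leaving a simply connected domain, and count the new boundary as part of $I$. By (\ref{eq:Y}), $\langle Y(\Omega)-Y(\Omega\setminus K)\rangle$ is the mean number of loops and $JJ$ chords that meet $K$, plus a term depending only on the boundary near $K$.

Regard the outside of $I$ as occupied and the outside of $J$ as vacant. Explore the interface from one of the two corners, and stop at a time $\sigma$ before it approaches $K$. Let $\Omega_\sigma$ be the unexplored component containing $K$, with $I$ and $J$ extended along the two sides of the path. Every revealed hexagon is connected to the arc of its own color, so
\[
Y(\Omega)-Y(\Omega\setminus K)=Y(\Omega_\sigma)-Y(\Omega_\sigma\setminus K).
\]
The colors in $\Omega_\sigma$ are still independent. Taking means, the local terms cancel, and
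\begin{equation}
\langle M(\Omega_\sigma)\rangle=\langle Z(\Omega_\sigma)\rangle-Z(\Omega).
\label{eq:exact}
\end{equation}
Here $Z$ is the mean number of $JJ$ chords meeting $K$. The quantity $M(\Omega_\sigma)$ is the mean number of loops, in a fresh configuration on $\Omega$, that meet $K$ and are not contained in $\Omega_\sigma$. The brackets average over the exploration.

Let $\Omega$ approximate a disc. Map the disc to the upper half-plane $\mathbb H$, so that $I$ and $J$ become the negative and positive half-axes. Take $K=\{z\in\overline{\mathbb H}:|z+10|\le1\}$, and let $\sigma$ be the exit time from a half-disc about $0$ of generic radius less than 1. The path and its Loewner driving function converge jointly to those of SLE$_6$ \cite{CN2,KS}, and we realize this convergence almost surely.

Let $g_t$ be the Loewner maps, with $g_t(z)=z+2t/z+\cdots$, and let $W_t$ be the driving function. Let $h_t$ map $\mathbb H\setminus g_t(K)$ onto $\mathbb H$, with $h_t(z)\sim z$ at infinity. We show that
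\begin{equation}
Z(\Omega_\sigma)\to-\frac{\sqrt3}{4\pi}\ln h'_\sigma(W_\sigma),\qquad
M(\Omega_\sigma)\to\lambda\Lambda_\sigma ,
\label{eq:limits}
\end{equation}
where $\Lambda_\sigma$ is the $\mu$-mass of loops in $\mathbb H$ meeting both $K$ and the SLE hull.

First suppose that the remaining domain is a fixed Jordan domain with piecewise smooth boundary. The statement for $M$ then follows from Werner's theorem. The event concerned depends only on the hull, and loops that touch such a boundary without crossing it have zero $\mu$-mass.

For $Z$ we use the theorem of Hongler and Smirnov \cite[Thm.~1, Cor.~2]{HS}. In a Jordan domain, the mean number of chords joining two disjoint boundary arcs tends to
\begin{equation}
\frac{\sqrt3}{2\pi}\iint\frac{dx\,dy}{(x-y)^2},
\label{eq:HS}
\end{equation}
integrated over the images of the arcs in $\partial\mathbb H$. (The coefficient corresponds to the strip of width $\sqrt3/2$ in their Theorem 1.)

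Let $J'=[\delta,1/\delta]$. Removing $K$ increases the number of chords from $J'$ to $I$ by exactly the number of ends in $J'$ of $JJ$ chords meeting $K$. Let $h$ map $\mathbb H\setminus K$ onto $\mathbb H$, with $h(0)=0$ and $h(z)\sim z$. By (\ref{eq:HS}), the mean increase tends to
\[
\frac{\sqrt3}{2\pi}\Big[\ln\frac{h(1/\delta)}{h(\delta)}-\ln\frac1{\delta^2}\Big],
\]
which approaches $-(\sqrt3/2\pi)\ln h'(0)$ as $\delta\to0$. The ends outside $J'$ are negligible by RSW. Each chord has two ends, so $Z\to-(\sqrt3/4\pi)\ln h'(0)$.

The actual boundary of $\Omega_\sigma$ is rough, and needs one more estimate. Use the coordinate $g_\sigma-W_\sigma$, in which the rough part lies in $[-4,4]$ and $K$ lies to the left of $-6$. Let $U_r$ be the Jordan domain obtained by deleting the rectangle $[-5,5]\times[0,r]$. For fine lattices, $U_r$ lies in $\Omega_\sigma$, and on $U_r$ the corresponding coordinate of $\Omega_\sigma$ converges uniformly to this one.

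Follow an interface from $K$ until it first enters the rectangle. It does so within $2r$ of one of $O(1/r)$ equally spaced real points $x$. For fixed $R<1$, say that the interface escapes if it later reaches distance $R$ from $x$ before ending.

An escape produces two disjoint interface crossings of the half-annulus $3r<|z-x|<R$, the first of them inside $U_r$. By (\ref{eq:HS}), the probability of an interface crossing inside $U_r$ is at most $Cr/R$ in the limit. The hexagons lining the second crossing, on the side away from the first, contain a crossing of one color. They are distinct from the hexagons lining the first, after shrinking the half-annulus slightly.

The probability of such a one-color crossing is at most some $q(r,R)$ that tends to zero with $r$, uniformly in $x$ and for fine lattices. Indeed, by the length--area lemma, one of the semicircles of radius between $3r$ and $\sqrt r$ has Euclidean length $O(|\ln r|^{-1/2})$. By Beurling's estimate, the crossing has Euclidean diameter at least $c(R)>0$. RSW then applies.

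Reimer's inequality \cite{Reimer} now bounds the limiting probability of any escape by
\[
O(1/r)\cdot(Cr/R)\cdot q(r,R),
\]
which tends to zero with $r$.

If nothing escapes, the loops meeting $K$ are the same in $U_r$ and in $\Omega_\sigma$. The chords meeting $K$ correspond one to one, with their ends displaced by at most $2R$. Their types therefore agree, unless an interface from $K$ comes within $2R$ of the tip. The probability of this tends to zero with $R$, by the same RSW bound.

All the counts are dominated by the number of interface arcs crossing a fixed region around $K$, which has an exponential tail. Letting the mesh, then $r$, then $R$ tend to zero proves (\ref{eq:limits}). The same domination justifies averaging over the exploration, and (\ref{eq:exact}) becomes
\begin{equation}
\lambda\langle\Lambda_\sigma\rangle=\frac{\sqrt3}{4\pi}\big\langle\ln h_0'(0)-\ln h'_\sigma(W_\sigma)\big\rangle .
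\label{eq:balance}
\end{equation}

The rest is the restriction calculus of Lawler, Schramm and Werner \cite[\S5]{LSW}. At $z=W_t$ one has $\partial_th'_t=h_t''^2/2h'_t-\frac43h_t'''$. Since $(dW_t)^2=6\,dt$, It\^o's formula gives
\begin{equation}
d\ln h'_t(W_t)=\frac{h''_t}{h'_t}\,dW_t+\frac53\,\mathcal Sh_t(W_t)\,dt,\qquad
\mathcal Sh=\frac{h'''}{h'}-\frac32\Big(\frac{h''}{h'}\Big)^2 .
\end{equation}
The coefficients are bounded up to time $\sigma$. The decomposition of Brownian loops into bubbles \cite{LW}, which extends from simple curves by approximating the driving function, gives
\[
\Lambda_\sigma=-\frac13\int_0^\sigma\mathcal Sh_t(W_t)\,dt .
\]
The average on the right of (\ref{eq:balance}) is thus $5\langle\Lambda_\sigma\rangle$. Since $\langle\Lambda_\sigma\rangle$ is positive and finite,
\begin{equation}
\lambda=\frac{5\sqrt3}{4\pi}.
\end{equation}
This completes the proof of (\ref{eq:main})--(\ref{eq:F}).

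\section{Spheres, tetrahedra and tori}

Any $S$ of genus zero is isometric to the Riemann sphere with a metric $\prod_k|z-z_k|^{d_k/3-2}|dz|^2$, where the $z_k$ are the vertices of degree other than 6. The determinant for this metric was found by Aurell and Salomonson \cite{AS} and proved by Kalvin \cite[Prop.~3.3]{Kalvin}. Inserting it in (\ref{eq:b}) gives
\begin{equation}
b(S)=-\frac{5\sqrt3}{288\pi}\sum_{j<k}(6-d_j)(6-d_k)\Big(\frac1{d_j}+\frac1{d_k}\Big)\ln|z_j-z_k|+\sum_kC_{d_k},
\label{eq:sphere}
\end{equation}
where the constants $C_d$ depend only on the degree. The excess number is thus a logarithmic pair energy of the conical points. For twelve vertices of degree 5, as in the duals of fullerenes, every pair has the coefficient $-\sqrt3/144\pi$.

Four vertices of degree 3 give a simpler formula. Let $\mathcal L$ be a sublattice of the triangular lattice, with shape $\tau=t+ir$. Identify $z$ with $\pm z+2\mathcal L$, enlarging $\mathcal L$ by an integer factor if necessary to obtain a simplicial complex. The result is a tetrahedron with congruent faces, possibly flattened, which is doubly covered by a torus of area $2A$.

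Its eigenfunctions are the even eigenfunctions of the torus, so each nonzero eigenvalue has half the multiplicity. The determinant of the torus is $2Ar|\eta(\tau)|^4$ \cite{OPS}, where $\eta$ is the Dedekind function. Hence
\begin{equation}
b=\frac{5\sqrt3}{16\pi}\ln\frac{A}{2r\,|\eta(\tau)|^4}.
\label{eq:tetra}
\end{equation}

This has the modular symmetries discussed in \cite{ZLK}. The function $r|\eta|^4$ is largest at $\tau=\omega\equiv e^{i\pi/3}$ \cite{OPS}, so at given area the regular tetrahedron has the smallest excess. For large $r$ and fixed $A$, the surface is a tube whose length is $r/2$ times its circumference, and (\ref{eq:tetra}) grows as $(5\sqrt3/24)(r/2)$. This agrees with the Coulomb-gas value $\tilde b=5\sqrt3/24$ of \cite{KZ}, which was not used in the proof.

As an example, consider the four sublattices of index 3. One has $\tau=\omega$, and the other three are congruent, with $\tau=3\omega$. The identity $|\eta(3\tau)\prod_{k=0}^2\eta((\tau+k)/3)|=|\eta(\tau)|^4$ shows that $r|\eta|^4$ is smaller for the second shape by the factor $3^{-2/3}$. The two tetrahedra have the same number of sites of each degree, and (\ref{eq:diff}) gives
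\begin{equation}
\lim_{L\to\infty}\,[N(S_{3\omega},L)-N(S_\omega,L)]=\frac{5\sqrt3\,\ln3}{24\pi}=0.12618\ldots
\end{equation}

On a flat torus there are no conical terms, and (\ref{eq:main}) is the limit that defines $b(r,t)$ in \cite{ZLK}. Any other surface $S$ conformally equivalent to that torus has
\begin{equation}
b(S)=b(r,t)-\frac{5\sqrt3}{8\pi}\ln\frac{\det'\Delta_S}{A\,r\,|\eta(\tau)|^4}.
\end{equation}
Thus $b$ is not itself a conformal invariant, and this formula gives its exact change.

\section{Conclusions}

We have shown that the excess cluster number exists on closed equilateral surfaces of every genus, once a local term is removed at each conical point. Within a conformal class, its variation is $-5\sqrt3/8\pi$ times that of $\ln(\det'\Delta/A)$. This determines it on every such surface of genus zero.

Three questions remain. We have not evaluated $B$ in positive genus, and in particular we have not derived the Coulomb-gas series for $b(r,t)$. We have not shown that $F_d(L)-\lambda\beta_d\ln L$ converges, although this does not affect (\ref{eq:diff}), where the conical terms cancel. Finally, the proof is for site percolation on the triangular lattice. We expect (\ref{eq:b}) to hold for other planar models, with only $n_c$ and the conical terms changing.

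\end{document}
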